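\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\Oh{\mathcal{O}}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\Rm{Rm}
\DeclareMathOperator\Ric{Ric}

\newtheorem{lem}{Lemma}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\numberwithin{lem}{section}

\title[Generic semiclassical spectral uniqueness]{Generic potentials are determined by their semiclassical trace invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every dimension $n\geq2$ a generic smooth confining potential on $\R^n$ is determined up to a rigid motion by its semiclassical trace invariants, and hence by its spectrum modulo $\Oh(h^\infty)$. On an arbitrary closed Riemannian manifold, the invariants of a generic potential determine the metric as well. No symmetry or analyticity is assumed. The proof attaches a small, rapidly oscillating bump to the potential and compares first variations.
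\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be either Euclidean space $\R^n$ or a closed connected Riemannian manifold of dimension $n$, with Laplacian $\Delta\geq0$ and volume element $dx$. We study the operator
\[
P_V=h^2\Delta+V,\qquad h>0,
\]
where $V\in C^\infty(M;\R)$ does not depend on $h$. In the Euclidean case we require that $V(x)\to\infty$ as $|x|\to\infty$. These potentials form an open set $\mathcal V$ in the Whitney $C^\infty$ topology, which is the usual $C^\infty$ topology when $M$ is closed. Thus $\mathcal V$ is a Baire space, and its residual subsets are dense.

The spectrum $\lambda_1\leq\lambda_2\leq\cdots$ of $P_V$ is discrete. For $f\in C_0^\infty(\R)$ one has the expansion (see \cite{HR,DS,GW})
\begin{equation}\label{trace}
\Tr f(P_V)\sim(2\pi h)^{-n}\sum_{k\geq0}I_k(f)h^{2k},\qquad
I_k(f)=\sum_{d=0}^{2k}\int_M G^{(k+d)}(V)\,Q_{k,d}\,dx,
\end{equation}
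where
\[
G(y)=\int_{\R^n}f(|\xi|^2+y)\,d\xi .
\]
Here $Q_{0,0}=1$, and $Q_{k,d}$ is a universal combination of complete contractions of $d$ factors $\nabla^jV$, $j\geq1$, and of factors $\nabla^i\Rm$. Giving these the weights $j$ and $i+2$, each contraction has total weight $2k$. By Abel inversion, on any half line $[y_0,\infty)$ we may take $G$ to be any smooth function vanishing near $+\infty$.

The numbers $I_k(f)$ are the \emph{trace invariants}. A \emph{competitor} of $V$ is a triple $(\tilde M,\tilde g,\tilde V)$ with the same dimension and the same trace invariants, where $\tilde M$ is Euclidean if $M$ is Euclidean and closed if $M$ is closed. In particular, such a triple is a competitor if for every $E$
\[
\sup\big\{|\lambda_j-\tilde\lambda_j|:\ \min(\lambda_j,\tilde\lambda_j)<E\big\}=\Oh(h^\infty),
\]
even if this is known only along one sequence $h\to0$. We prove the following.

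\begin{thm}
Let $n\geq2$, and let $(M,g)$ be $\R^n$ or any closed connected Riemannian manifold. There is a residual set of potentials $V\in\mathcal V$ with this property: for every competitor $(\tilde M,\tilde g,\tilde V)$ of $V$ there is an isometry $\Psi:(M,g)\to(\tilde M,\tilde g)$ such that $\tilde V\circ\Psi=V$.
\end{thm}

Only $V$ is generic. The metric $g$ and the competitor are arbitrary.

Whether the semiclassical spectrum determines the potential is a basic question of inverse spectral theory; see the survey \cite{DH}. In dimension one, Colin de Verdi\`ere \cite{C} showed that it does under generic conditions, and Guillemin and Wang \cite{GW} gave a proof based on \eqref{trace}. In higher dimensions the uniqueness theorems known to us require special structure. Guillemin and Uribe \cite{GU} treat analytic potentials which are even in each variable, and Hezari \cite{He} weakens this symmetry assumption. Datchev, Hezari and Ventura \cite{DHV} show that radial potentials are determined among all smooth ones. To our knowledge the generic case has been open in every dimension $n\geq2$.

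Some hypothesis on $V$ is needed. Colin de Verdi\`ere \cite{C} observed that if two bumps are added to $x^2$, then one of them can be reflected without changing the trace invariants. Guillemin and Hezari \cite{GH}, adapting an argument of Fulling and Kuchment \cite{FK}, proved that the exact spectrum can detect this reflection. Their idea is to treat a bump as a perturbation and to separate the two potentials by a first variation, which Hadamard's formula computes.

Our proof also uses a bump and a first variation, but against a competitor which is not known in advance. Our bump oscillates at a frequency $N\to\infty$, and we take the first variation of an oscillatory integral which $V$ shares with its competitors. To reproduce this variation, a competitor has to carry an oscillating bump of its own, whose Sobolev norms are fixed by the trace invariants. We choose our bump to be extremal for the Cauchy--Schwarz inequality relating the variation to these norms. This forces a new invariant of the competitor to agree with that of $V$, and the argument can be repeated.

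Three ingredients are borrowed. Heat invariants were used to bound Sobolev norms by Melrose \cite{Me}, by Osgood, Phillips and Sarnak \cite{OPS}, and by Brooks, Perry and Petersen \cite{BPP}. The distribution of $V$, and the integrals of $|\nabla V|^2$ over its level sets, are the data used in \cite{C,GW,DHV}. Embedding a manifold by the successive derivatives of one function along a flow is an idea of Takens \cite{T}.

\subsection{Remarks}
\begin{itemize}
\item The theorem is false without genericity in every dimension. If $\alpha$ and $\beta$ are supported in disjoint annuli centered at the origin, then by \eqref{trace} the potentials $|x|^2+\alpha(x)+\beta(Rx)$, $R\in O(n)$, all have the same trace invariants. In general they are not congruent.
\item For closed $M$ and generic $V$, the spectra of $\Delta+\tau V$ for any infinite set of coupling constants $\tau$ determine $(M,g,V)$. Indeed, the heat coefficients of $\Delta+\tau V$ are polynomials in $\tau$. Their coefficients give \eqref{trace} for all polynomial $G$, and therefore for all $G$. This applies in particular to the isospectral manifolds of Sunada \cite{S}.
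\item The residual set is not explicit. We also prove nothing about a single value of $h$, or about the case $V=0$.
\end{itemize}

\section{Proof of Theorem}

Let $X$ denote differentiation along the vector field $\nabla V$, and put
\[
F_j=X^jV,\qquad\text{so that}\qquad F_0=V,\quad F_1=|\nabla V|^2,\quad F_{j+1}=\langle\nabla V,\nabla F_j\rangle .
\]
The map $F^m=(F_0,\dots,F_m):M\to\R^{m+1}$ is proper. Let $\mu_m$ be the push-forward of $dx$ under $F^m$. We write $y_0,\dots,y_m$ for the coordinates on $\R^{m+1}$.

For $\eta\in\mathbb Q^{m+1}$ with $\eta_m\neq0$, set $\phi=\eta\cdot F^m$. Let $\nu_{m,\eta}$ be the push-forward of the measure
\[
(X\phi)^{2m}\,dx\quad\text{on the set }\{\nabla\phi\neq0\}
\]
under the map $(F^m,|\nabla\phi|^2)$. A tilde denotes the corresponding object for a competitor.

\begin{proof}
We use two lemmas, which are proved below. Lemma \ref{variation} says that if $\mu_m=\tilde\mu_m$ for all competitors of a generic $V$, then also
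\begin{equation}\label{domination}
\nu_{m,\eta}\leq\tilde\nu_{m,\eta}\qquad\text{for all }\eta
\end{equation}
for all competitors of a generic $V$. Lemma \ref{embedding} says that for generic $V$ the map $F^{2n}$ is an injective immersion on $\{\nabla V\neq0\}$. We may also assume that $V$ is a Morse function, so that its critical set is discrete.

We first show by induction on $m$ that $\mu_m=\tilde\mu_m$ for generic $V$. For $m=0$ this follows from $I_0(f)=\int G(V)\,dx$. Assume it for $m$, so that \eqref{domination} holds. We claim that
\begin{equation}\label{next}
\mu_{m+1}\leq\tilde\mu_{m+1}\quad\text{on }\{y_1>0\}.
\end{equation}
For $m=0$ this is \eqref{domination} with $\phi=V$. For $m\geq1$ take $\phi=F_0+\delta F_m$, with $\delta\neq0$ rational. Then
\[
X\phi=F_1+\delta F_{m+1},\qquad
\frac{|\nabla\phi|^2-F_1}{2\delta}=F_{m+1}+\frac\delta2|\nabla F_m|^2 .
\]
Let $H\geq0$ be continuous and compactly supported on $\R^{m+2}$. Apply \eqref{domination} to the function $(y,q)\mapsto H\big(y,(q-y_1)/(2\delta)\big)$ and let $\delta\to0$. We obtain
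\[
\int F_1^{2m}H(F^{m+1})\,dx\leq\int\tilde F_1^{2m}H(\tilde F^{m+1})\,dx,
\]
which gives \eqref{next}. Since $\mu_{m+1}$ is carried by $\{y_1>0\}$, we have $\mu_{m+1}\leq\tilde\mu_{m+1}$ everywhere. The two measures give the same finite mass to each set $\{y_0<b\}$, so they are equal. This completes the induction.

Now take $m=2n$, and write
\[
F=F^m,\qquad M'=\{\nabla V\neq0\},\qquad \tilde M'=\{\nabla\tilde V\neq0\}.
\]
Comparing the supports of $\mu_m$ and $\tilde\mu_m$ gives $F(M')=\tilde F(\tilde M')$. The map $F:M'\to\{y_1>0\}$ is a proper embedding. Hence
\[
\psi=F^{-1}\circ\tilde F:\tilde M'\to M'
\]
is smooth, proper and surjective, and it pushes volume forward to volume.

Let $x$ be a regular value of $\psi$, with preimages $\tilde x_1,\dots,\tilde x_r$. Then
\begin{equation}\label{sheets}
\sum_{i=1}^r|\det d\psi(\tilde x_i)|^{-1}=1 .
\end{equation}
Choose $\eta$ with $X\phi(x)\neq0$. The point $(F(x),|\nabla\phi(x)|^2)$ lies in the support of $\nu_{m,\eta}$, and so in that of $\tilde\nu_{m,\eta}$. Therefore $|\nabla\tilde\phi(\tilde x_i)|=|\nabla\phi(x)|$ for some $i$. Since $\tilde\phi=\phi\circ\psi$, this says that
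\[
\prod_{i=1}^r\big(|d\psi(\tilde x_i)^*\xi|^2-|\xi|^2\big)=0\qquad\text{for }\xi=d\phi(x).
\]
As $F$ is an immersion, these covectors are dense in $T_x^*M$. So the polynomial on the left vanishes identically, and hence so does one of its factors. Thus some $d\psi(\tilde x_i)$ is a linear isometry, and \eqref{sheets} forces $r=1$.

By Sard's theorem the critical values of $\psi$ form a null set, and their preimage is null because $\psi$ preserves measure. By continuity $d\psi$ is an isometry at every point. Then all values are regular, $r=1$ always, and $\psi$ is a Riemannian isometry of $\tilde M'$ onto $M'$.

Since $n\geq2$, removing a closed discrete set does not change distances. So $\psi^{-1}$ extends to a $1$-Lipschitz map $\Psi:M\to\tilde M$. It satisfies $\tilde V\circ\Psi=V$ and is therefore proper. The set $\tilde M'$ is dense, because $\tilde\mu_1(\{y_1=0\})=0$, so $\Psi$ is onto. It follows that $\tilde M\setminus\tilde M'$ is discrete as well. Hence $\Psi$ preserves distances and is an isometry.
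\end{proof}

\begin{rem}
The perturbation argument gives only the inequality \eqref{domination}, because a competitor might respond to our bump more efficiently than $V$ does. Equality comes from the volumes of the sublevel sets. This is why the invariants $F_j$ are added one at a time.
\end{rem}

\begin{rem}
The assumption $n\geq2$ is used only in the last paragraph of the proof. On the line a critical point disconnects $M$, and the isometries on its two sides have to be matched separately.
\end{rem}

We turn to the two lemmas. Both use the linearization of $F_j$ with respect to $V$. From the recursion for $F_j$, it is a differential operator of order $j$ of the form
\begin{equation}\label{linearization}
F_0'v=v,\qquad F_j'v=2X^jv+\text{lower order terms}\quad(j\geq1).
\end{equation}

\begin{lem}\label{embedding}
For a residual set of $V$, the map $F^{2n}$ is an injective immersion on $\{\nabla V\neq0\}$.
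\end{lem}

\begin{proof}
Consider the open set of jets with $\nabla V\neq0$. The function $F_j$ depends on the $j$-jet, and by \eqref{linearization} its differential in the variables of order $j$ is nonzero. So $F^{2n}$ is a submersion on jets. The condition $F^{2n}(x)=F^{2n}(x')$, $x\neq x'$, therefore has codimension $2n+1>\dim(M\times M)$. By the multijet transversality theorem \cite{GG} it is generically avoided.

Similarly, for a unit vector $\omega$, the number $dF_j(\omega)$ depends on the $(j+1)$-jet. Its variation in the variables of order $j+1$ is a nonzero multiple of $\nabla^{j+1}v(\omega,\nabla V,\dots,\nabla V)$, which is a nonzero linear form. Hence the condition $dF^{2n}(\omega)=0$ has codimension $2n+1$. The unit sphere bundle has dimension $2n-1$, so by transversality this condition too is generically avoided.
\end{proof}

The next lemma is the main step. The estimates that it takes from the trace invariants are proved in \S\ref{Sobolev}.

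\begin{lem}\label{variation}
Let $m\geq0$. Suppose that $\mathcal G\subset\mathcal V$ is residual and that $\mu_m=\tilde\mu_m$ for every $V\in\mathcal G$ and every competitor of $V$. Then there is a residual set of $V$ for which every competitor satisfies \eqref{domination}.
\end{lem}

\begin{proof}
There are countably many $\eta$, so we fix one. Write $F=F^m$ and $q=|\nabla\phi|^2$. We use brackets, as in $F[W]$, to indicate the potential when necessary.

\medskip
\noindent\emph{Step 1: Reduction to nowhere dense sets.}
For a real function $a\in C_0^\infty(\R^{m+1})$ and a positive continuous function $w$ on $[0,\infty)$, put
\[
\sigma=a(F)(X\phi)^m,\qquad J(V)=\int\sigma^2w(q)^2\,dx .
\]
Fix $b$ with $\supp a\subset\{y_0<b-1\}$. For an integer $l\geq1$, call a triple $(M,g,V)$ \emph{$l$-controlled} if:
\begin{itemize}
\item[(a)] the set $\{V\leq b+3\}$ has volume at most $l$, and on it $|\nabla^jV|\leq l$ for $0\leq j\leq m+2$;
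\item[(b)] $|\Rm|\leq l$, and the injectivity radius is at least $1/l$;
\item[(c)] $|\nabla\phi|\geq1/l$ at each point where $F$ is within distance $1/l$ of $\supp a$.
\end{itemize}
Let $\mathcal E(a,w,l)$ be the set of $V\in\mathcal G$ which have a competitor such that both triples are $l$-controlled and
\begin{equation}\label{deficit}
J(\tilde V)\leq J(V)-1/l .
\end{equation}
We will show that $\mathcal E(a,w,l)$ is nowhere dense.

Let us see that this suffices. Let $w$ run through a countable family which is dense for locally uniform convergence. Let $a$ run through a countable family with the following property: each nonnegative continuous function with compact support in an open set $O$ is a uniform limit of functions $a^2$ supported in a fixed compact subset of $O$. Take $V\in\mathcal G$ outside all the resulting sets $\mathcal E(a,w,l)$, and take any competitor. The set
\[
Z=F(\{\nabla\phi=0\})\cup\tilde F(\{\nabla\tilde\phi=0\})
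\]
is closed. If $\supp a$ avoids $Z$, then both triples are $l$-controlled for all large $l$, and so $J(V)\leq J(\tilde V)$. By approximation and a partition of unity, $\nu_{m,\eta}\leq\tilde\nu_{m,\eta}$ over the complement of $Z$.

It remains to check that $\nu_{m,\eta}$ gives no mass to $Z\times\R$. The set $\eta\cdot Z$ consists of critical values of $\phi$ and $\tilde\phi$, so it is null by Sard's theorem. Its preimage under $\phi$ in $\{\nabla\phi\neq0\}$ is then null too. This proves \eqref{domination}.

\medskip
\noindent\emph{Step 2: The bump.}
Suppose that $\mathcal E=\mathcal E(a,w,l)$ is dense in a nonempty open set $\mathcal U$, and fix $V\in\mathcal E\cap\mathcal U$. Choose an integer $s\geq4(m+n)+13$ so large that $V+v\in\mathcal U$ whenever $v$ is smooth, supported in $\{V\leq b\}$, and sufficiently small in $C^{s-1}$.

By (a) and (c), the values of $q$ on the set in (c) lie in a compact subinterval of $(0,\infty)$ which is the same for all $l$-controlled triples. Let $K\subset(0,\infty)$ be a compact neighborhood of this interval. By the Weierstrass theorem there is a real polynomial $p(\lambda)$, divisible by $\lambda^s$ and positive on $K$, with $1/p$ as close to $w$ on $K$ as we please. We choose it so that, for all $l$-controlled triples,
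\begin{equation}\label{Jp}
|J_p-J|\leq\frac1{3l},\qquad\text{where}\quad J_p=\int\frac{\sigma^2}{p(q)^2}\,dx .
\end{equation}
With $\sigma$, $q$ and $\phi$ computed from $V$, define
\[
v_N=N^{-s}\,\frac{\sigma}{p(q)^2}\,\cos(N\phi).
\]
For large $N$ we have $V+v_N\in\mathcal U$. So we can choose $V_N\in\mathcal E$ with
\[
\|V_N-V-v_N\|_{C^N(M)}\leq N^{-N}.
\]
Let $(M_N,g_N,W_N)$ be a competitor of $V_N$ as in the definition of $\mathcal E$. From now on constants are independent of $N$.

The $H^k$ norm of $V_N$ on $\{V_N<b+3\}$ is $\Oh(1+N^{k-s})$, so Lemmas \ref{geometry} and \ref{norms} apply. They show that the manifolds $(M_N,g_N)$ have uniformly bounded geometry, and that
\begin{equation}\label{apriori}
\|W_N\|_{H^k(\{W_N<b+2\})}\leq C_k(1+N^{k-s})\qquad\text{for all }k.
\end{equation}
Put $p_N=p(N^{-2}\Delta)$. Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $(-\infty,b]$ and to $0$ on $[b+1,\infty)$. Lemma \ref{norms} also gives
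\[
\int\chi(W_N)(p_NW_N)^2dx=\int\chi(V_N)(p_NV_N)^2dx+\Oh(N^{-2s-1}).
\]
Since $p$ is divisible by $\lambda^s$, on compact sets we have
\[
N^sp_NV_N=\frac{\sigma}{p(q)}\cos(N\phi)+\Oh(N^{-1}).
\]
Hence, with $\Omega_N=\{W_N<b\}$,
\begin{equation}\label{budget}
N^{2s}\int_{\Omega_N}(p_NW_N)^2dx\leq\tfrac12J_p(V)+o(1).
\end{equation}

\medskip
\noindent\emph{Step 3: The first variation.}
Consider the functional
\[
\mathcal I_N(W)=\int a(F[W])\,e^{iN\phi[W]}\,dx .
\]
It is the integral of a function against $\mu_m$. Since $V_N\in\mathcal G$, we have
\begin{equation}\label{equal}
\mathcal I_N(V_N)=\mathcal I_N(W_N).
\end{equation}

To expand the right side we split $W_N$ into low and high frequencies. Take cutoffs $\zeta_N$, with uniform bounds on all derivatives, which equal $1$ on $\{W_N<b+1\}$ and are supported in $\{W_N<b+2\}$. By \eqref{apriori}, $\zeta_NW_N$ is bounded in $H^s$. Set
\[
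\Lambda=N^{2/3},\qquad W^\flat=\mathbf 1_{[0,\Lambda^2]}(\Delta)(\zeta_NW_N),\qquad v=\zeta_NW_N-W^\flat .
\]
The spectral theorem and the Sobolev inequality give
\begin{equation}\label{split}
\|W^\flat\|_{H^k}\leq C_k\Lambda^{\max(k-s,0)},\qquad
\|v\|_{L^2}\leq C,\qquad
\|v\|_{C^{m+1}}\leq C\Lambda^{m+1+n-s}.
\end{equation}
We work on $\Omega_N$, where $W_N=W^\flat+v$, and we mark with $\flat$ the quantities computed from $W^\flat$. For large $N$, the function $a(F^\flat)$ has compact support in $\Omega_N$, and $q^\flat\in K$ on this support.

Let $\mathcal S$ be the class of $N$-dependent tensors $u$ with $\|\nabla^ju\|_{L^\infty}\leq C_j\Lambda^j$ for all $j$. It is closed under products and under composition with fixed smooth functions. By \eqref{split} it contains $\nabla^jW^\flat$ for $j\leq s-n$.

Taylor's formula gives
\[
\mathcal I_N(W_N)=\mathcal I_N(W^\flat)+\mathcal I_N'(W^\flat)v+\Oh\big(N^2\|v\|_{C^m}^2\big).
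\]
The remainder is $\Oh(N^{-s-1})$, by \eqref{split} and the choice of $s$. The first term is $\Oh(N^{-\infty})$: the phase $\phi^\flat$ is not stationary, and each integration by parts gains a factor $\Lambda/N=N^{-1/3}$. In the second term we use \eqref{linearization} and integrate by parts to remove all derivatives from $v$. The highest power of $N$ arises when the variation of $F_m$ occurs in the exponent and all $m$ derivatives fall on the exponential. Thus
\begin{equation}\label{first}
\mathcal I_N(W_N)=\gamma N^{m+1}\int v\,A\,e^{iN\phi^\flat}dx+\Oh(N^{-s-1}),
\end{equation}
where $A\in\mathcal S$ is supported in $\supp a(F^\flat)$ and
\[
A=\sigma^\flat+\Oh(N^{-1}).
\]
The nonzero constant $\gamma$ equals $i\eta_0$ if $m=0$, and $2i(-i)^m\eta_m$ if $m\geq1$.

The same calculation applies on $M$, with $V$ in place of $W^\flat$ and $V_N-V$ in place of $v$. Inserting the formula for $v_N$, we find
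\begin{equation}\label{ours}
\mathcal I_N(V_N)=\gamma N^{m+1-s}\big(\tfrac12J_p(V)+o(1)\big).
\end{equation}

\medskip
\noindent\emph{Step 4: Comparison.}
If $B\in\mathcal S$ is supported in $\supp a(F^\flat)$, then
\[
p_N\big(Be^{iN\phi^\flat}\big)=\big(p(q^\flat)B+N^{-1/3}B_1\big)e^{iN\phi^\flat},
\]
where $B_1\in\mathcal S$ is supported in the same set. Since $p$ is positive on $K$, finitely many iterations produce such a $B$ with
\[
p_N\big(Be^{iN\phi^\flat}\big)=Ae^{iN\phi^\flat}+\Oh(N^{-s-1}),\qquad
B=\frac{\sigma^\flat}{p(q^\flat)}+\Oh(N^{-1/3}).
\]
Insert this into \eqref{first} and move $p_N$ onto $v=W_N-W^\flat$. The contribution of $W^\flat$ is negligible. Indeed, each monomial $\lambda^j$ of $p$ has $j\geq s$, and then
\[
\|(N^{-2}\Delta)^jW^\flat\|_{L^2}\leq CN^{-s}(\Lambda/N)^{2j-s}=o(N^{-s}).
\]
By \eqref{budget} the error term in $B$ is negligible too. Now combine \eqref{equal}, \eqref{first} and \eqref{ours}, divide by $\gamma N^{m+1-s}$, and take real parts:
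\begin{equation}\label{key}
\tfrac12J_p(V)=\int_{\Omega_N}\big(N^sp_NW_N\big)\,\frac{\sigma^\flat}{p(q^\flat)}\cos(N\phi^\flat)\,dx+o(1).
\end{equation}
Because $\phi^\flat$ is not stationary and $v\to0$ in $C^{m+1}$, we have
\[
\int_{\Omega_N}\frac{(\sigma^\flat)^2}{p(q^\flat)^2}\cos^2(N\phi^\flat)\,dx=\tfrac12J_p(W_N)+o(1).
\]
The Cauchy--Schwarz inequality, applied to \eqref{key} together with \eqref{budget}, gives
\[
J_p(V)\leq J_p(V)^{1/2}J_p(W_N)^{1/2}+o(1).
\]
Therefore $\liminf J_p(W_N)\geq J_p(V)$. On the other hand, \eqref{deficit} and \eqref{Jp} give
\[
J_p(W_N)\leq J_p(V_N)-\frac1{3l}=J_p(V)-\frac1{3l}+o(1).
\]
This contradiction shows that $\mathcal E$ is nowhere dense.
\end{proof}

\section{Sobolev estimates from the trace invariants}\label{Sobolev}

It remains to prove the estimates used in Step 2. Throughout this section $(M,g)$, $b$ and $l$ are fixed. We say that a family of manifolds has \emph{uniformly bounded geometry} if the injectivity radii are bounded below and each derivative of the curvature is bounded above. On such a family the Sobolev, Gagliardo--Nirenberg and elliptic estimates hold with uniform constants.

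\begin{lem}\label{geometry}
The manifolds underlying all $l$-controlled competitors of all potentials on $(M,g)$ have uniformly bounded geometry.
\end{lem}

\begin{proof}
Only the closed case needs proof. In \eqref{trace}, choose $G(y)=y^k/k!$ on an interval containing the ranges of both potentials. Then $I_k(f)=\int Q_{k,0}\,dx$, which up to sign is the $k$-th heat invariant of the metric. So $\tilde g$ has the same heat invariants as the fixed metric $g$, and in particular the same volume.

The rest is the argument of \cite{BPP}. Let $k\geq3$ and $r=k-2$. By Gilkey's formula \cite{G}, the $k$-th heat invariant is, up to sign, a positive combination of $\|\nabla^r\Ric\|_{L^2}^2$ and $\|\nabla^r\mathrm{Scal}\|_{L^2}^2$, plus terms at least cubic in the curvature. By the Bianchi identities, the quadratic part controls $\|\nabla^r\Rm\|_{L^2}^2$ modulo terms of the same kind. These terms contain at most $2r-2$ derivatives in total. Since $|\Rm|\leq l$, interpolation \cite[\S12]{Ha} bounds them by
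\[
C\big(1+\|\nabla^r\Rm\|_{L^2}^{2-2/r}\big).
\]
Hence $\|\nabla^r\Rm\|_{L^2}\leq C_r$ for all $r$. Condition (b) gives uniform Sobolev inequalities, and the pointwise bounds follow.
\end{proof}

Let $t<t'\leq b+3$. For an $l$-controlled triple, condition (a) shows that the distance between $\{V<t\}$ and $\{V\geq t'\}$ is at least $(t'-t)/l$. So there is a cutoff $\zeta$ which equals $1$ on $\{V<t\}$, is supported in $\{V<t'\}$, and has uniform bounds on all derivatives. We write
\[
\|V\|_{k,t}=1+\|V\|_{H^k(\{V<t\})}.
\]

\begin{lem}\label{leading}
Let $k\geq3$ and $t<t'\leq b+3$. Let $\chi$ be smooth and vanish on $[t,\infty)$, and choose $f$ so that $G^{(k+2)}=\chi$ on $[-l,\infty)$. Put $c_k=k!/(2(2k+1)!)$. For $l$-controlled triples of uniformly bounded geometry, each of the quantities
\[
c_k^{-1}I_k(f),\qquad \int\chi(V)\,\Delta^iV\,\Delta^jV\,dx\quad(i+j=k,\ \ i,j\geq1)
\]
differs from $\int\chi(V)|\nabla^kV|^2dx$ by at most
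\begin{equation}\label{error}
C\|V\|_{k-1,t'}\Big(\|V\|_{k-1,t'}+\sum_{r\leq2k}\|\chi^{(r)}(V)\nabla^kV\|_{L^2}\Big).
\end{equation}
\end{lem}

\begin{proof}
These quantities are sums of integrals
\[
\int\theta(V)\;T*\nabla^{j_1}V*\cdots*\nabla^{j_d}V\,dx,\qquad j_i\geq1,
\]
where $*$ denotes contraction and $\theta$ vanishes on $[t,\infty)$. There are two types of terms. In the first, $T$ involves the curvature and $\sum j_i\leq2k-2$. In the second, $T$ is constant, $\sum j_i=2k$, and $\theta=G^{(k+d)}$, which equals $\chi^{(d-2)}$ when $d\geq2$. This description is preserved by integrating by parts and by commuting derivatives. By moving derivatives off the factor of highest order, we arrange that all $j_i\leq k-1$ in terms of the first type, and that all $j_i\leq k$ in terms of the second.

To estimate them, put $u=\nabla^2(\zeta V)$ and $\rho=k-3$. The tensor $u$ is uniformly bounded, and $\|u\|_{H^\rho}\leq C\|V\|_{k-1,t'}$. Factors with $j_i\leq2$ are bounded. For the others we use the Gagliardo--Nirenberg inequality
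\[
\|\nabla^ju\|_{L^{2\rho/j}}\leq C\|u\|_{H^\rho}^{j/\rho},\qquad 1\leq j\leq\rho .
\]
There are three cases.

Suppose first that all $j_i\leq k-1$. Then $\sum(j_i-2)_+\leq2\rho$. This is clear if at most two of the $j_i$ exceed $1$, and otherwise it follows from $\sum j_i\leq2k$. H\"older's inequality bounds the term by $C\|V\|_{k-1,t'}^2$.

Suppose next that $j_1=k$ and $d\geq3$. The other factors have total order $k$, and there are at least two of them. Hence $\sum_{i\geq2}(j_i-2)_+\leq\rho$, and their product has $L^2$ norm at most $C\|V\|_{k-1,t'}$ on $\{V<t\}$. So this term is also bounded by \eqref{error}.

Finally suppose that $d=2$ and $j_1=j_2=k$. Two integrations by parts exchange a derivative on the first factor with one on the second, at the cost of terms already estimated. So every complete contraction of $\nabla^kV\otimes\nabla^kV$ may be replaced by $|\nabla^kV|^2$. This proves the assertion about $\Delta^iV\Delta^jV$. It also proves the assertion about $I_k(f)$, with some universal constant $c_k$.

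We compute this constant on a flat torus, with $f(\lambda)=e^{-\lambda}$ and $V=\epsilon v$. The error terms are then $\Oh(\epsilon^3)$. By Duhamel's formula, the coefficient of $\epsilon^2$ in $\Tr e^{-P_V}$ is
\[
\frac{(4\pi h^2)^{-n/2}}2\int_0^1\big\langle e^{-\tau(1-\tau)h^2\Delta}v,v\big\rangle\,d\tau+\Oh(h^\infty).
\]
Here $G(y)=\pi^{n/2}e^{-y}$. Comparing the coefficients of $h^{2k-n}$ gives
\[
c_k=\frac1{2\,k!}\int_0^1\tau^k(1-\tau)^k\,d\tau=\frac{k!}{2(2k+1)!}.\qedhere
\]
\end{proof}

\begin{lem}\label{norms}
Let $s\geq3$. Let $V_N$ be potentials on $(M,g)$ with competitors $(M_N,g_N,W_N)$, and suppose that all these triples are $l$-controlled. Assume that $\|V_N\|_{k,b+3}\leq C_k(1+N^{k-s})$ for all $k$. Then
\begin{equation}\label{bound}
\|W_N\|_{k,t}\leq C_{k,t}(1+N^{k-s})\qquad\text{for all $k$ and all }t<b+3 .
\end{equation}
Moreover, if $p$ is a polynomial divisible by $\lambda^s$, $p_N=p(N^{-2}\Delta)$, and $\chi$ is smooth and vanishes on $[b+1,\infty)$, then
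\begin{equation}\label{identity}
\int\chi(W_N)(p_NW_N)^2dx=\int\chi(V_N)(p_NV_N)^2dx+\Oh(N^{-2s-1}).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{geometry} we may apply Lemma \ref{leading} to all the triples with uniform constants.

We prove \eqref{bound} by induction on $k$. For $k\leq2$ it follows from (a). Let $k\geq3$, and choose $t<t_1<t_2<b+3$. Take a smooth $\chi_0\geq0$ which equals $1$ on $(-\infty,t]$ and $0$ on $[t_1,\infty)$, and apply Lemma \ref{leading} with the weight $\chi_1=\chi_0^{4k}$. This weight satisfies $|\chi_1^{(r)}|\leq C\chi_1^{1/2}$ on $[-l,\infty)$ for $r\leq2k$.

Applied to $V_N$, the lemma gives $|I_k(f)|\leq C(1+N^{k-s})^2$. The potential $W_N$ has the same $I_k(f)$. So if
\[
Y^2=\int\chi_1(W_N)|\nabla^kW_N|^2dx,
\]
then
\[
Y^2\leq C(1+N^{k-s})^2+C\|W_N\|_{k-1,t_2}\big(\|W_N\|_{k-1,t_2}+Y\big).
\]
The induction hypothesis now gives $Y\leq C(1+N^{k-s})$, which proves \eqref{bound}.

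For \eqref{identity}, expand the squares. Each side is the same finite linear combination of terms
\[
N^{-2k}\int\chi(W)\,\Delta^iW\,\Delta^jW\,dx,\qquad k=i+j\geq2s,
\]
with $W=W_N$ or $W=V_N$. By \eqref{bound} and the hypothesis on $V_N$, the error \eqref{error} is $\Oh(N^{2(k-s)-1})$ in both cases. So each such term equals $N^{-2k}c_k^{-1}I_k(f)+\Oh(N^{-2s-1})$. Since $I_k(f)$ is the same for $V_N$ and $W_N$, this proves \eqref{identity}.
\end{proof}

\end{document}
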